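\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\debar}{\bar{\partial}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}
\title[Cousin problems on domains of finite type]{Uniform Algebras and Cousin Problems on Domains of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite type. We prove that the sheaves on $\Ob$ of bounded and of continuous holomorphic functions have no higher cohomology. In particular, Cousin problems can be solved with sup-norm estimates, although for $n\geq3$ the $\debar$-equation in general cannot. We also show that $A(\Omega)$ is strongly tight, that $H^\infty+\cC$ is a closed algebra, that the cluster value theorem holds, and that the corona problem and the peak point problem are local. The proofs rest on a stratification of the conormal bundle of $b\Omega$ by totally real sets.
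\end{abstract}

\maketitle

\section{Introduction}

Two classical facts underlie much of the function theory of a strictly pseudoconvex domain $\Omega$. The first is that an additive Cousin problem with bounded data has a bounded solution. The second is that multiplication by a continuous function preserves the algebra $A(\Omega)=\mathcal O(\Omega)\cap\cC(\Ob)$ up to a compact operator. Both come from the sup-norm and H\"older estimates for $\debar$ of Henkin, Grauert--Lieb and Kerzman; see \cite{Range,CG}. Du \cite{Du} has recently shown that for every $n\geq 3$ such estimates fail on some bounded pseudoconvex domain in $\C^n$ with real-analytic boundary. This leaves open whether the two facts themselves hold on domains of finite type. We will prove that they do.

Throughout, $\Omega\subset\C^n$, $n\geq2$, is a bounded pseudoconvex domain with $\cC^\infty$ boundary, and finite type means finite D'Angelo type \cite{DA}. We let $\sH$ be the sheaf on $\Ob$ whose germs at $p$ are represented by bounded holomorphic functions on $U\cap\Omega$, where $U$ is a neighborhood of $p$. The germs that are continuous up to $b\Omega$ form a subsheaf $\sA$.

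Our main result is the following.

\begin{theorem}\label{cousin}
If $\Omega$ is of finite type, then
\[
H^q(\Ob,\sH)=H^q(\Ob,\sA)=0,\qquad q\geq1.
\]
In particular, for each finite open cover $\{U_i\}$ of $\Ob$ there is a constant $C$ such that every additive cocycle $c_{ij}\in H^\infty(U_i\cap U_j\cap\Omega)$ can be written
\[
c_{ij}=c_j-c_i,\qquad c_i\in H^\infty(U_i\cap\Omega),\qquad \max\|c_i\|_\infty\leq C\max\|c_{ij}\|_\infty .
\]
If the $c_{ij}$ are sections of $\sA$, then the $c_i$ can be taken to be sections of $\sA$.
\end{theorem}

Thus an equation $\debar u=\alpha$ has a bounded solution on $\Omega$ as soon as it has one near each point of $\Ob$.

\begin{theorem}\label{tight}
If $\Omega$ is of finite type, then for every $g\in\cC(\Ob)$ the operator
\[
A(\Omega)\to\cC(\Ob)/A(\Omega),\qquad f\mapsto gf+A(\Omega),
\]
is compact. Moreover, $H^\infty(\Omega)+\cC(\Ob)$ is a closed subalgebra of $L^\infty(\Omega)$.
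\end{theorem}

A uniform algebra with the first property is called strongly tight. Such an algebra and its dual have the Dunford--Pettis property \cite{Saccone}, so this is true of $A(\Omega)$.

\begin{theorem}\label{corona}
Let $\Omega$ be of finite type.
\begin{itemize}
\item[(i)] Functions $f_1,\dots,f_m\in H^\infty(\Omega)$ generate the unit ideal of $H^\infty(\Omega)$ if and only if they generate the unit ideal of $\sH_p$ for each $p\in\Ob$.
\item[(ii)] For $f\in H^\infty(\Omega)$ and $p\in b\Omega$, the cluster set of $f$ at $p$ is the set of values $\phi(f)$, where $\phi$ runs over the characters of $H^\infty(\Omega)$ with $\phi(z_j)=p_j$ for all $j$.
\end{itemize}
\end{theorem}

The last theorem needs finite type at one point only. We write $c_D(z;v)$ for the supremum of $|df_z(v)|$ over all holomorphic $f$ with $|f|\leq1$ on $D$; this is the Carath\'eodory metric of $D$.

\begin{theorem}\label{local}
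Let $p\in b\Omega$ be a point of finite type and let $U$ be a neighborhood of $p$.
\begin{itemize}
\item[(i)] If there is a section $f$ of $\sA$ over $U\cap\Ob$ with $f(p)=1$ and $|f|<1$ elsewhere, then $p$ is a peak point for $A(\Omega)$.
\item[(ii)] There is a constant $C$ such that $c_{U\cap\Omega}(z;v)\leq C\,c_\Omega(z;v)$ for all $z\in\Omega$ near $p$ and all $v\in\C^n$.
\end{itemize}
\end{theorem}

Note that Theorems \ref{corona} and \ref{local} reduce the corona problem and the existence of peak functions to local questions. They do not answer those questions.

Results of this kind have been available on domains where $\debar$ satisfies H\"older estimates. Besides the strictly pseudoconvex ones, these include the domains of finite type that lie in $\C^2$ \cite{FK}, have diagonalizable Levi form \cite{FKM}, or are convex \cite{DFF}. Tightness was introduced by Cole and Gamelin \cite{CG}. The Dunford--Pettis property is due to Bourgain \cite{Bourgain} for the ball, and to Li and Russo \cite{LR} for strictly pseudoconvex domains and for finite type in $\C^2$. For $H^\infty+\cC$ see Rudin \cite{Rudin}, and for cluster values see McDonald \cite{McD}. On general weakly pseudoconvex domains the closest result we know is that of Beatrous and Range \cite{BR}. They obtain sup-norm estimates for forms that vanish near the weakly pseudoconvex points. This handles a Cousin problem when the overlaps avoid those points, which in general cannot be arranged. As far as we know, all four theorems are new for $n\geq3$, even for real-analytic boundaries.

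The idea of the proofs comes from Samuelsson and Wold \cite{SW}. They stratify the graph of a pluriharmonic map by the vanishing of $\debar$-Jacobians. In the absence of holomorphic disks each layer is totally real, and an approximating function can be built one layer at a time. We do this for the graph $N\subset\C^n\times\PP^{n-1}$ of the complex Gauss map of $b\Omega$, which Webster \cite{Webster} showed to be totally real over Levi nondegenerate points. We do not know that $N$ is holomorphically convex, so we only construct functions whose $\debar$ vanishes to high order on $N$. In return we get partitions of unity. These functions then serve as symbols of operators that cut off a bounded holomorphic function with a $\debar$-error that is several times differentiable up to the boundary. Such an error can be removed by $L^2$ methods. The operators are finite order versions of microdifferential operators acting on holomorphic functions, cf.\ Bony and Schapira \cite{BS}. Stratifications of $b\Omega$ itself were used for approximation in $\C^2$ by Forn\ae ss and Nagel \cite{FN}.

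\section{Preliminaries}

\subsection{Known results}
Fix a defining function $\rho\in\cC^\infty(\C^n)$ for $\Omega$ that is constant outside a large ball. We write $W^{n+2}$ for the $L^2$ Sobolev space of order $n+2$. The space $W^{n+2}(\Omega)$ embeds in $\cC^1(\Ob)$, and compactly in $\cC(\Ob)$. We will use three results.

\begin{itemize}
\item[(K)] (Kohn \cite{Kohn73}.) For $q\geq1$ there is a bounded linear operator $G$ from the $\debar$-closed $(0,q)$-forms in $W^{n+2}(\Omega)$ to the $(0,q-1)$-forms in $W^{n+2}(\Omega)$ with $\debar G\alpha=\alpha$.
\item[(S)] (Amar \cite{Amar}, Bell \cite{Bell}.) For each neighborhood $U$ of a point $p\in b\Omega$ there is a smoothly bounded pseudoconvex domain $D\subset U\cap\Omega$ that coincides with $\Omega$ near $p$.
\item[(C)] (Catlin \cite{Catlin}.) If $p\in b\Omega$ is of finite type, there are a neighborhood $V$ of $p$ and $c,\eta>0$ with the following property. For each small $\delta>0$ there is a smooth function $\lambda_\delta$ on $V\cap\{-\delta<\rho<0\}$ with $|\lambda_\delta|\leq1$ whose complex Hessian is at least $c\delta^{-2\eta}$.
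\end{itemize}

\subsection{A stratification of the conormal bundle}
Let $p\in b\Omega$. After a linear change of coordinates, $\Omega$ has near $p$ a defining function
\[
r=\operatorname{Re}z_n+\varphi(z_1,\dots,z_{n-1},\operatorname{Im}z_n).
\]
Its level sets are translates of $b\Omega$, so they are pseudoconvex. Put $r_j=\partial r/\partial z_j$ and $\gamma_j=r_j/r_n$.

A \emph{chain} at $p$ is a finite sequence of smooth germs $\Delta_1,\dots,\Delta_m$, each of the form
\[
\Delta_k=\det(\partial g_i/\partial\bar z_j)_{i,j=1}^n .
\]
Here each $g_i$ is either one of $\gamma_1,\dots,\gamma_{n-1}$, or a smooth germ with
\[
|g_i|^\mu\leq C\big(r^2+|\Delta_1|^2+\dots+|\Delta_{k-1}|^2\big)
\]
for some positive integer $\mu$ and some $C$.

\begin{lemma}\label{chain}
If $p$ is of finite type, there is a chain at $p$ with $\Delta_m(p)\neq0$.
\end{lemma}

Chains are a variant of Kohn's algorithm for subelliptic multipliers. For real-analytic boundaries the termination of that algorithm is due to Kohn \cite{Kohn79} and Diederich--Forn\ae ss \cite{DF}. We know of no published proof for smooth boundaries, and we prove the lemma in Section \ref{chainsection}.

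Let $\theta=(\partial\rho/\partial z_1,\dots,\partial\rho/\partial z_n)$ and $Z=\C^n\times\PP^{n-1}$, and put
\[
w_0(z,[\xi])=\rho(z)^2+\frac{|\xi\wedge\theta(z)|^2}{|\xi|^2},\qquad
N=\{w_0=0\}=\{(z,[\theta(z)]):z\in b\Omega\}.
\]

\begin{proposition}\label{strat}
Let $E\subset b\Omega$ be a compact set of points of finite type. There are smooth functions $w_0\leq w_1\leq\dots\leq w_m$ on $Z$ such that $w_m>0$ on $E\times\PP^{n-1}$, and such that for each $k\geq1$
\[
w_k=w_{k-1}+|\psi J|^2,\qquad J=\det(\partial h_i/\partial\bar\zeta_j)_{i,j=1}^{2n-1}.
\]
Here $\zeta$ is a holomorphic chart on $Z$, the function $0\leq\psi\leq1$ is smooth with compact support in the chart, and $h=(h_1,\dots,h_{2n-1})$ is a smooth map with $|h|^\mu\leq Cw_{k-1}$ near $\supp\psi$. All these data depend on $k$.
\end{proposition}

\begin{proof}
Let $p\in E$ and take a chain as in Lemma \ref{chain}. Near $(p,[\theta(p)])$ we use the coordinates $z$ and $\eta_j=\xi_j/\xi_n$, $j<n$. There $r^2\leq Cw_0$ and $|\eta_j-\gamma_j|^2\leq Cw_0$. Choose cutoff functions $\psi_1,\psi_2,\dots$ with small supports, each equal to $1$ near $(p,[\theta(p)])$ and near the support of the next one. Put $w_k=w_{k-1}+|\psi_k\Delta_k|^2$.

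Suppose that $\Delta_k$ is formed from $g_1,\dots,g_n$. Let $h$ consist of the $n-1$ functions $\bar\eta_j-\bar\gamma_j$ and of $g_1,\dots,g_n$, with any $\gamma_j$ among the latter replaced by $\gamma_j-\eta_j$. Then $|h|^\mu\leq Cw_{k-1}$ near $\supp\psi_k$ for some $\mu$. The last $n$ functions do not depend on $\bar\eta$, so $J=\pm\Delta_k$. The last $w_k$ is positive near $(p,[\theta(p)])$. We now carry out this construction for finitely many points $p$ in succession.
\end{proof}

Put $N_k=\{w_k=0\}$, so that $N=N_0\supset\dots\supset N_m$. The layer $N_{k-1}\setminus N_k$ lies in the set where $h=0$ and $\debar h_1\wedge\dots\wedge\debar h_{2n-1}\neq0$. It is therefore totally real.

\subsection{Almost holomorphic functions on stratified totally real sets}
Estimates on $Z$ are understood to be locally uniform. Functions of $z$ are also regarded as functions on $Z$.

\begin{proposition}\label{symbol}
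Let $\chi\in\cC^\infty(\C^n)$, and assume that all points of $E=b\Omega\cap\supp\debar\chi$ are of finite type. For every $\epsilon>0$ and every integer $M\geq1$ there is a $\sigma\in\cC^{M+1}(Z)$ such that
\begin{itemize}
\item[(a)] $\sigma(z,[\xi])=\chi(z)$ if $z\notin\supp\debar\chi$,
\item[(b)] $|\sigma-\chi|<\epsilon$ on $N$,
\item[(c)] the derivatives of order $\leq M$ of $\debar\sigma$ are $O(w_0^M)$.
\end{itemize}
\end{proposition}

\begin{proof}
We show by descending induction on $k$ that the statement holds, for all $M$, with $N_k$ and $w_k$ in place of $N$ and $w_0$. For $k=m$ take $\sigma=\chi$, which is holomorphic near $N_m$.

Let $M$ be given, and let $\sigma$ satisfy the statement for $k$ with a large integer $M'$, to be chosen below. Replace $\sigma$ by $\phi\sigma+(1-\phi)\chi$, where $0\leq\phi\leq1$ is smooth, equals $1$ near $N_k$, and is supported in $\{|\sigma-\chi|<\epsilon\}$. This preserves (a) and (c), and now $|\sigma-\chi|<\epsilon$ everywhere.

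Let $h,J,\psi,\mu$ be as in Proposition \ref{strat}, and put $\Delta=\psi J$. On $\{\Delta\neq0\}$ there are unique $(0,1)$ vector fields $D_i$ with $D_ih_j=\delta_{ij}$. They commute, their coefficients are smooth functions divided by $J$, and $\debar v=\sum(D_iv)\debar h_i$ for any function $v$. Let $l=(\mu+1)M$, and let $\vartheta$ be a smooth function equal to $1$ on $[0,1/3]$ and to $0$ on $[2/3,\infty)$. We use the usual formula for almost holomorphic extension from a totally real set (cf.\ \cite{HW}), and define
\[
u=\vartheta\Big(\frac{w_{k-1}}{|\Delta|^2}\Big)\sum_{1\leq|\alpha|\leq l}\frac{(-h)^\alpha}{\alpha!}D^\alpha\sigma
\]
where $\Delta\neq0$, and $u=0$ elsewhere.

On the set $\{w_{k-1}<|\Delta|^2\}$ we have $|J|^2\geq|\Delta|^2\geq w_k/2$. Consider on this set a derivative of order $\leq M+1$ of $u$, or a derivative of order $\leq M$ of $D^\alpha D_i\sigma$ with $|\alpha|=l$. It is a linear combination of derivatives of order $\leq l+M$ of $\debar\sigma$. The coefficients are $O(w_k^{-L})$, with $L$ independent of $M'$. If $M'\geq L+l+M+1$, all these derivatives are thus $O(w_k^{M+1})$. The function $u$ is $\cC^{M+1}$ off $N_k$, and $w_k=O(\operatorname{dist}(\cdot,N_k)^2)$, so it follows that $u\in\cC^{M+1}(Z)$.

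We claim that $\sigma+u$ satisfies the statement for $k-1$. Since $u$ vanishes on any open set where $\debar\sigma=0$, we have (a). Since $u=0$ on $N_{k-1}$, we have (b). Where $w_{k-1}\geq|\Delta|^2/3$ we have $w_k\leq4w_{k-1}$, and (c) follows from the estimates above. Where $w_{k-1}<|\Delta|^2/3$ the sum telescopes:
\[
D_i(\sigma+u)=\sum_{|\alpha|=l}\frac{(-h)^\alpha}{\alpha!}D^\alpha D_i\sigma .
\]
The derivatives of order $\leq M$ of the right hand side are $O(|h|^{l-M})=O(w_{k-1}^M)$.
\end{proof}

\subsection{Operators on bounded holomorphic functions}
From now on $K=2n+6$ and $M=K+n+2$. A \emph{symbol} is a function $\sigma\in\cC^{M+1}(Z)$ that satisfies (c). The symbols form an algebra.

\begin{proposition}\label{operator}
Let $\varrho>0$. To each pair $(\chi,\sigma)$, with $\chi\in\cC^\infty(\C^n)$ and $\sigma$ a symbol, one can associate a linear operator $T$, depending linearly on the pair, such that the following holds. Let $V\subset U$ be open sets with $\operatorname{dist}(V,\C^n\setminus U)>\varrho$, and let $f\in H^\infty(U\cap\Omega)$. Then $Tf$ is a $\cC^1$ function on $V\cap\Omega$, its value at $z$ depends only on the restriction of $f$ to $B(z,\varrho)\cap\Omega$, and
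\begin{itemize}
\item[(i)] $Tf=gf+Rf$, where $g\in\cC(\Ob)$ is independent of $f$ and $R$ is a compact operator from $H^\infty(U\cap\Omega)$ to $\cC(\overline{V\cap\Omega})$,
\item[(ii)] $\|\debar Tf\|_{W^{n+2}(V\cap\Omega)}\leq C\|f\|_\infty$,
\item[(iii)] $Tf(z)=\chi(z)f(z)$ at each $z$ where $\sigma(z,\cdot)\equiv\chi(z)$.
\end{itemize}
If a given pair satisfies $|\sigma-\chi|<\epsilon$ on $N$, one can arrange that $|g-\chi|<\epsilon$ on $\Ob$.
\end{proposition}

\begin{proof}
We work in a thin collar $\{|\rho|\leq\delta\}$. Let $\langle\cdot,\cdot\rangle$ be the bilinear pairing on $\C^n$, let $\nu=\bar\theta/|\theta|^2$, and put
\[
\tau=\langle\xi,\nu(z)\rangle,\qquad \xi'=\xi-\tau\theta(z).
\]
For a polynomial $B(z,\xi)=\sum B_\alpha(z)\xi^\alpha$ we write
\[
B_t[f](z)=\sum B_\alpha(z)\,(\partial^\alpha f)(z-t\nu(z)),\qquad 0\leq t\leq\delta .
\]
Thus $\tau$ stands for the derivative along $\nu(z)$. Likewise $\xi_j'$ stands for the derivative along $v_j=e_j-\theta_j\nu$, where $e_j$ is the $j$th basis vector, and $\langle\theta,v_j\rangle=0$.

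Let $z\in\Omega$ and $d=|\rho(z)|+t$. By Taylor's formula, if $\delta$ and $c$ are small, the points
\[
z-t\nu+a\nu+\sum a_jv_j,\qquad |a|\leq cd,\quad |a_j|\leq c\sqrt d,
\]
lie in $\Omega\cap B(z,\varrho)$. Give the monomial $\tau^j\xi'^\beta$ the \emph{weight} $j+|\beta|/2$. The Cauchy estimates give
\begin{equation}\label{cauchy}
|(\tau^j\xi'^\beta)_t[f](z)|\leq C\,d^{-j-|\beta|/2}\|f\|_\infty .
\end{equation}

We regard $\sigma$ as a function of $(z,\xi)$ that is homogeneous of degree $0$ in $\xi$, and put $\sigma_\beta(z)=\partial_\xi^\beta\sigma(z,\theta(z))/\beta!$. Let
\[
S(z,\xi)=\sum_{|\beta|\leq K}\sigma_\beta(z)\tau^{-|\beta|}\xi'^\beta,\qquad B=\tau^{K+1}(S-\sigma_0).
\]
Then $B$ is a polynomial in $\xi$. Define
\[
T'f=\sigma_0f+\frac1{K!}\int_0^\delta t^KB_t[f]\,dt,\qquad Tf=(1-\kappa)\chi f+\kappa T'f,
\]
where $0\leq\kappa\leq1$ is smooth, equals $1$ near $b\Omega$, and is supported in $\{|\rho|<\delta\}$. Property (iii) is immediate. We have $g=(1-\kappa)\chi+\kappa\sigma_0$, so the last assertion holds if $\delta$ is small.

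The monomials in $B$ have weight at most $K+1/2$. By \eqref{cauchy} the integrand is at most $Ct^{-1/2}\|f\|_\infty$. For $t_1>0$ the integral over $[t_1,\delta]$ involves only derivatives of $f$ on a compact subset of $U\cap\Omega$, so by the Arzel\`a--Ascoli theorem it defines a compact operator into the continuous functions. Letting $t_1\to0$ gives (i).

It remains to prove (ii). Away from $b\Omega$ it follows from the Cauchy estimates, since the $\sigma_\beta$ are of class $\cC^{n+3}$. So it is enough to estimate $XT'f$, where $X=\partial/\partial\bar z_l$.

We first compute $XS$. By homogeneity, $S$ is the holomorphic Taylor polynomial of $\sigma(z,\cdot)$ at the point $\xi^0=\tau\theta(z)$, evaluated at $\xi$:
\[
S=\sum_{|\beta|\leq K}\frac1{\beta!}\,\partial_\xi^\beta\sigma(z,\xi^0)\,(\xi-\xi^0)^\beta .
\]
When we apply $X$, the terms containing $X\xi_j^0$ telescope, and only those with $|\beta|=K$ remain. Note that $X\xi^0_j$ is linear in $\xi$. In the terms containing $X\bar\xi^0_j=(X\bar\tau)\bar\theta_j+\bar\tau X\bar\theta_j$, the part with $X\bar\tau$ drops out, because $\sum\bar\xi_j\,\partial\sigma/\partial\bar\xi_j=0$. Using homogeneity again, we get
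\begin{equation}\label{Bprime}
B':=\tau^{K+1}XS=\sum_{|\beta|=K}\sum_i b_{\beta i}(z)\,\xi'^\beta\xi_i+\sum_{|\beta|\leq K}b_\beta(z)\,\tau^{K+1-|\beta|}\xi'^\beta,
\end{equation}
where the $b_{\beta i}$ are of class $\cC^{n+2}$ and
\[
b_\beta=\frac1{\beta!}\Big(\partial^\beta_\xi\frac{\partial\sigma}{\partial\bar z_l}+\sum_j(X\bar\theta_j)\,\partial^\beta_\xi\frac{\partial\sigma}{\partial\bar\xi_j}\Big)(z,\theta(z)).
\]
Since $w_0(z,[\theta(z)])=\rho(z)^2$, the derivatives of order $\leq n+2$ of $b_\beta$ are $O(\rho^{2M})$.

Next let $a(s)=e^{-s}\sum_{j\leq K}s^j/j!$, so that $a'(s)=-s^Ke^{-s}/K!$ and
\[
\frac{\tau^{K+1}}{K!}\int_0^\delta t^Ke^{-t\tau}dt=1-a(\delta\tau).
\]
For $f=e^{\langle\xi,\cdot\rangle}$ we thus have $T'f/f=\sigma_0+(S-\sigma_0)(1-a(\delta\tau))$. Hence
\[
XT'f/f=(XS)(1-a(\delta\tau))+a(\delta\tau)X\sigma_0-\delta(S-\sigma_0)a'(\delta\tau)X\tau .
\]
The last two terms add up to $B''e^{-\delta\tau}$, where $B''$ is a polynomial in $\xi$ with $\cC^{n+2}$ coefficients. Therefore
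\begin{equation}\label{dbarT}
XT'f=\frac1{K!}\int_0^\delta t^KB'_t[f]\,dt+B''_\delta[f]
\end{equation}
for exponentials $f$, first for $\tau\neq0$ and then by continuity for all $\xi$. Differentiating in $\xi$ gives \eqref{dbarT} for polynomials. At a fixed $z$ both sides depend only on $f$ near the segment from $z$ to $z-\delta\nu(z)$, and near this segment $f$ is a uniform limit of polynomials. So \eqref{dbarT} holds for all $f$.

The last term in \eqref{dbarT} involves $f$ only on a compact subset of $U\cap\Omega$, and it satisfies the required estimate. Consider the integral. A first order derivative of $b(z)(\tau^j\xi'^\beta)_t[f](z)$ is a sum of terms of the same kind, in which $b$ is differentiated at most once and the weight has increased by at most $1$. This is because every linear form in $\xi$ is a combination of $\tau$ and the $\xi'_j$. By \eqref{cauchy} and \eqref{Bprime}, the derivatives of order $\leq n+2$ of $t^KB'_t[f]$ are bounded by
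\[
C\,t^K\big(d^{-K/2-1-(n+2)}+|\rho|^{2M}d^{-K-1-(n+2)}\big)\|f\|_\infty .
\]
Since $K/2=n+3$, $t\leq d$ and $|\rho|\leq d$, this is at most $C\|f\|_\infty$.
\end{proof}

\section{Proof of Theorem \ref{cousin}}

We treat $\sH$ first. Let $\mathscr G$ be the sheaf on $\Ob$ of germs of bounded functions $u$ on sets $U\cap\Omega$ with $\debar u\in W^{n+2}(U\cap\Omega)$.

We claim that the map $H^q(\Ob,\sH)\to H^q(\Ob,\mathscr G)$ is zero for $q\geq1$. Represent a class by a \v Cech cocycle $c$ on a finite open cover $\{U_i\}$. After shrinking the cover we may assume that the components of $c$ are bounded. Choose open sets $V_i\subset\subset U_i$ that still cover $\Ob$, and choose $\varrho<\min\operatorname{dist}(V_i,\C^n\setminus U_i)$. Let $\chi_i\in\cC_0^\infty(V_i)$ be such that the interiors of the sets $\{\chi_i=1\}$ cover $\Ob$, and let $\sigma_i$ be the symbols given by Proposition \ref{symbol}. Let $T_i$ be the operator associated with the pair
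\[
\Big(\chi_i\prod_{j<i}(1-\chi_j),\ \ \sigma_i\prod_{j<i}(1-\sigma_j)\Big).
\]
By (a), this pair is zero over the complement of $\supp\chi_i$, and the sum of all the pairs is $(1,1)$ over $\Ob$. By Proposition \ref{operator}(iii), $T_if$ vanishes off $\supp\chi_i$, and $\sum T_if=f$. Define
\[
b_{i_1\dots i_q}=\sum_lT_l\,c_{l\,i_1\dots i_q}\qquad\text{on }V_{i_1}\cap\dots\cap V_{i_q}\cap\Omega,
\]
where the $l$th term is extended by zero outside $V_l$. By Proposition \ref{operator}, $b$ is a cochain with values in $\mathscr G$. The cocycle relation shows that the coboundary of $b$ is $\sum T_lc=c$. This proves the claim.

Let $\mathscr W^q$ be the sheaf on $\Ob$ of germs of $(0,q)$-forms $\alpha$ with $\alpha$ and $\debar\alpha$ in $W^{n+2}$, and let $\mathscr Z\subset\mathscr W^1$ be the subsheaf of closed forms. Apply (K) to small balls and to the domains in (S). This shows that the sequences
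\[
0\to\sH\to\mathscr G\xrightarrow{\debar}\mathscr Z\to0,\qquad
0\to\mathscr Z\to\mathscr W^1\xrightarrow{\debar}\mathscr W^2\xrightarrow{\debar}\cdots
\]
are exact. The sheaves $\mathscr W^q$ are fine, so (K) applied to $\Omega$ gives $H^q(\Ob,\mathscr Z)=0$ for $q\geq1$. It also shows that $H^0(\Ob,\mathscr G)\to H^0(\Ob,\mathscr Z)$ is onto. By the long exact sequence, $H^q(\Ob,\sH)\to H^q(\Ob,\mathscr G)$ is injective for $q\geq1$. Hence $H^q(\Ob,\sH)=0$.

The proof for $\sA$ is the same, with the germs in $\mathscr G$ required to be continuous up to $b\Omega$. The $T_i$ preserve such continuity by Proposition \ref{operator}(i).

Finally, let $c_{ij}$ be a bounded cocycle on a finite cover $\{U_i\}$. The first \v Cech cohomology of a cover injects into $H^1(\Ob,\sH)$, so $c_{ij}=c_j-c_i$ with sections $c_i$ of $\sH$ over $U_i\cap\Ob$. With $V_l$ as above, $c_l$ is bounded on $V_l\cap\Omega$, and $c_i=c_l+c_{li}$ on $U_i\cap V_l\cap\Omega$. So each $c_i$ is bounded. The estimate now follows from the open mapping theorem. The same argument applies to bounded sections of $\sA$. \qed

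\section{Proof of Theorem \ref{tight}}

Let $\chi\in\cC^\infty(\C^n)$ and $\epsilon>0$. Propositions \ref{symbol} and \ref{operator}, with $U=V=\C^n$, give an operator $Tf=gf+Rf$ with $|g-\chi|<\epsilon$. For $f\in H^\infty(\Omega)$ we have
\begin{equation}\label{split}
gf=(Tf-G\debar Tf)+(G\debar Tf-Rf).
\end{equation}
The second term defines a compact operator $H^\infty(\Omega)\to\cC(\Ob)$. The first term is in $H^\infty(\Omega)$, and it is in $A(\Omega)$ if $f$ is. So the operator $f\mapsto gf+A(\Omega)$ is compact. The functions $g$ obtained in this way are dense in $\cC(\Ob)$, and the first assertion follows by taking norm limits.

By \eqref{split} we also have $gH^\infty(\Omega)\subset H^\infty(\Omega)+\cC(\Ob)$ for a dense set of $g$. It therefore only remains to show that this sum is closed. Cover $\Ob$ by finitely many open sets $U_j$ for which there are vectors $v_j$ with $(U_j\cap\Ob)+tv_j\subset\Omega$ for all small $t>0$. Let $g\in\cC(\Ob)$ and $f\in H^\infty(\Omega)$ satisfy $\|g-f\|_\infty<\epsilon$. For small $t$ the function $f_j=f(\cdot+tv_j)$ is a section of $\sA$ over $U_j\cap\Ob$ within $2\epsilon$ of $g$. By Theorem \ref{cousin}, $f_j-f_i=c_j-c_i$ with sections $c_j$ of $\sA$ bounded by $4C\epsilon$. The functions $f_j-c_j$ define an element of $A(\Omega)$, and so
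\[
\operatorname{dist}(g,A(\Omega))\leq(2+4C)\operatorname{dist}(g,H^\infty(\Omega)).
\]
Thus $\cC(\Ob)/A(\Omega)\to L^\infty(\Omega)/H^\infty(\Omega)$ has closed range. The preimage of this range in $L^\infty(\Omega)$ is $H^\infty(\Omega)+\cC(\Ob)$. \qed

\begin{remark}
The proofs of Theorems \ref{cousin} and \ref{tight} go through if the set of points of infinite type is compact and totally disconnected. One takes $\chi$ and the $\chi_i$ locally constant near that set.
\end{remark}

\section{Proofs of Theorems \ref{corona} and \ref{local}}

\emph{Proof of Theorem \ref{corona}.}
If $f_1,\dots,f_m$ generate the unit ideal in every stalk, then the Koszul complex $\sH\otimes\Lambda^\bullet\C^m$ of $(f_1,\dots,f_m)$ is an exact complex of sheaves of finite length. By Theorem \ref{cousin} its terms are acyclic, so the complex of global sections is exact. This gives the nontrivial direction of (i).

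A cluster value at $p$ is attained at a character, by compactness of the spectrum. Conversely, suppose that $\lambda$ is not a cluster value of $f$ at $p$. Then $f-\lambda$ is invertible in $\sH_p$, and at any other point of $\Ob$ one of the functions $z_j-p_j$ is invertible. By (i) these $n+1$ functions generate $H^\infty(\Omega)$, so no character annihilates all of them. \qed

\medskip

\emph{Proof of Theorem \ref{local}.}
The points of finite type form an open subset of $b\Omega$ \cite{DA}. Choose $\chi\in\cC_0^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ near $p$, such that $b\Omega\cap\supp\chi$ consists of points of finite type. Let $U'\subset\subset U\setminus\{p\}$ be a neighborhood of $\supp\debar\chi$, and let $T$ be given by Propositions \ref{symbol} and \ref{operator} with $\varrho$ small.

For $f\in H^\infty(U\cap\Omega)$ we extend $Tf$ and $\chi f$ by zero to $\Omega$, and put $Ef=Tf-G\debar Tf\in H^\infty(\Omega)$. Since $Tf=\chi f$ off $\supp\debar\chi$, we have
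\begin{equation}\label{ext}
\|Ef-\chi f\|_\infty+\|G\debar Tf\|_{\cC^1(\Ob)}\leq C\sup_{U'\cap\Omega}|f| .
\end{equation}

If $f$ is as in (i), then $E(f^k)\in A(\Omega)$ and $\|E(f^k)-\chi f^k\|_\infty\to0$. So $E(f^k)$ is a bounded sequence that tends to $1$ at $p$, and to $0$ uniformly outside each neighborhood of $p$. By Bishop's criterion \cite[Chapter II, \S11]{Gamelin}, $p$ is a peak point.

For (ii), let $|f|\leq1$. Near $p$ we have $f=Ef+G\debar Tf$, so \eqref{ext} gives $|df_z(v)|\leq C(c_\Omega(z;v)+|v|)$. Finally, $|v|\leq Cc_\Omega(z;v)$ because $\Omega$ is bounded. \qed

\section{Proof of Lemma \ref{chain}}\label{chainsection}

Assuming that the lemma fails, we will find a formal complex curve in $b\Omega$ over a field of germs, and from it actual disks that contradict (C). Steps 3 and 4 adapt an argument of Diederich and Forn\ae ss \cite{DF}. The parity argument and the vector fields used there are as in Zaitsev's formal version \cite{Zaitsev}.

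\subsection*{Step 1: A prime ideal}
Let $\mathcal R$ be the ring of complex valued smooth germs at $p$. Let $I$ be the set of $g\in\mathcal R$ with $|g|^\mu\leq C(r^2+\sum|\Delta_k|^2)$ for some $\mu$, some $C$ and some chain. Two chains can be concatenated, so $I$ is an ideal. It is proper by our assumption, and it has the following properties:
\begin{itemize}
\item $r\in I$;
\item $g\in I$ whenever $|g|^\mu\leq C\sum|h_i|$ with finitely many $h_i\in I$;
\item $\det(\partial g_i/\partial\bar z_j)\in I$ whenever $g_1,\dots,g_n\in I\cup\{\gamma_1,\dots,\gamma_{n-1}\}$.
\end{itemize}

Let $\pp$ be a prime ideal minimal over $I$. Since $I$ is radical, for each $h\in\pp$ there is an $e\notin\pp$ with $eh\in I$. Given $h_1,\dots,h_l\in\pp$, $g\notin\pp$, $\mu\geq1$ and $c>0$, there are points $q$ arbitrarily close to $p$ with
\begin{equation}\label{points}
\sum|h_i(q)|<c\,|g(q)|^\mu .
\end{equation}
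Otherwise, choosing $e\notin\pp$ with all $eh_i\in I$, we would get $|eg|^\mu\leq C\sum|eh_i|$, and hence $eg\in\pp$. In particular, $\pp$ is closed under conjugation.

Let $\F$ be the field of fractions of $\mathcal R/\pp$, and write $[f]\in\F$ for the class of $f$. A vector field $X=\sum a_j\,\partial/\partial x_j$, with $a_j\in\F$ and real coordinates $x_1,\dots,x_{2n}$, acts by $Xf=\sum a_j[\partial f/\partial x_j]$. Call $X$ \emph{tangent} if $X\pp=0$. A tangent field induces a derivation of $\F$. The commutator of two such derivations again comes from a tangent field, since the second order terms cancel.

By the third property of $I$, the vectors $([\partial g/\partial\bar z_j])_j$, $g\in I\cup\{\gamma_1,\dots,\gamma_{n-1}\}$, do not span $\F^n$. So there is a nonzero field $Y=\sum b_j\,\partial/\partial\bar z_j$ that annihilates all these $g$. It is tangent, because $[e]Yh=Y(eh)=0$ for $h$ and $e$ as above. The equations $Y\gamma_j=0$ say that
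\begin{equation}\label{null}
Yr_j=\lambda[r_j],\qquad j=1,\dots,n,
\end{equation}
for some $\lambda\in\F$.

\subsection*{Step 2: A formal manifold}
Let $\mathfrak g$ be the $\F$-span of $Y$, $\bar Y$ and their iterated brackets. It is closed under brackets and conjugation. Let $d=\dim_\F\mathfrak g$. Choose $d$ of the real coordinates whose differentials form a basis of $\mathfrak g^*$, and let $D_1,\dots,D_d$ be the dual basis. The fields $D_i-\bar D_i$ and $[D_i,D_j]$ lie in $\mathfrak g$ and annihilate these coordinates. So the $D_i$ are real and commute. Hence
\[
a\mapsto a^\sharp=\sum_\alpha\frac{D^\alpha a}{\alpha!}\,t^\alpha
\]
is a ring homomorphism $\F\to\F[[t_1,\dots,t_d]]$. For $X=\sum a_iD_i\in\mathfrak g$ put $X^\sharp=\sum a_i^\sharp\,\partial/\partial t_i$. Then $(Xa)^\sharp=X^\sharp a^\sharp$ and $[X,X']^\sharp=[X^\sharp,X'^\sharp]$. A star will denote conjugation of the coefficients of a series or a vector field.

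Put $\Gamma=[z]^\sharp-[z]\in\F[[t]]^n$. For $f\in\mathcal R$ let $\hat f(\zeta,\bar\zeta)$ be the series with coefficients $[\partial^\alpha\debar^\beta f]/\alpha!\beta!$. Then
\[
[f]^\sharp=\hat f(\Gamma(t),\Gamma^*(t)).
\]
Indeed, both sides define families $(F_f)_{f\in\mathcal R}$ with $F_f(0)=[f]$ and $\partial_{t_i}F_f=\sum_jF_{\partial f/\partial x_j}\partial_{t_i}[x_j]^\sharp$, and these relations determine the coefficients recursively.

We now let $t=u+iy$ be complex and define
\[
\tilde f=\hat f(\Gamma(t),\Gamma^*(\bar t))\in\F[[u,y]].
\]
At $y=0$ we have $\tilde f=[f]^\sharp(u)$. So the real series $\tilde r$ lies in the ideal $(y)$ generated by $y_1,\dots,y_d$. Also $Y^\sharp\Gamma=(Yz)^\sharp=0$, and hence $Y^\sharp\tilde r=0$. We are going to show that $\tilde r=0$.

\subsection*{Step 3: Pseudoconvexity}
For $z$ near $p$ and $v\in\C^n$ let
\[
H(z,v)=\sum r_{j\bar l}(z)\,v'_j\bar v'_l,\qquad v'=v-\frac{\sum r_j(z)v_j}{r_n(z)}\,e_n,
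\]
where $r_{j\bar l}=\partial^2r/\partial z_j\partial\bar z_l$. The level sets of $r$ are pseudoconvex, so $H\geq0$.

By a \emph{holomorphic field} we mean $W=\sum a_j(t)\,\partial/\partial t_j$ with $a_j\in\F[[t]]$. Its conjugate is $\bar W=\sum a_j^*(\bar t)\,\partial/\partial\bar t_j$. Let $H_W\in\F[[u,y]]$ be obtained from $H$ by replacing each coefficient $f$ by $\tilde f$, and $v$ by $W\Gamma$. By the chain rule,
\begin{equation}\label{HW}
H_W\equiv\bar WW\tilde r\quad\bmod\ (W\tilde r,\ \bar W\tilde r).
\end{equation}
We claim that
\begin{equation}\label{odd}
\text{if $H_W\in(y)^m$ and $m$ is odd, then $H_W\in(y)^{m+1}$.}
\end{equation}

Suppose not. Among the terms of $H_W$ of degree $m$ in $y$, let those of lowest degree in $u$ have degree $j$ in $u$. Substitute $u=s^2u_0$ and $y=s^{2j+1}y_0$, with generic $u_0,y_0\in\R^d$. This gives a series in $s$ of odd order $k=2j+m(2j+1)$. It is the formal value of $H$ along series $\zeta(s),v(s)\in\F[[s]]^n$, with $s$ real and $\zeta(0)=0$.

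Truncate $\zeta$ and $v$ after degree $k$, and let $e\notin\pp$ be a real common denominator of their coefficients. Replacing $s$ by $[e]s$ and $v$ by $[e]v$, we may assume that the coefficients come from $\mathcal R$. Evaluating them at points $q$ near $p$ gives polynomials $\zeta_q(s)$ and $v_q(s)$, and
\[
0\leq H(q+\zeta_q(s),v_q(s))=\sum_{i\leq k}h_i(q)s^i+O(|s|^{k+1})
\]
uniformly in $q$. Here the $h_i$ are real, $h_i\in\pp$ for $i<k$, and $h_k\notin\pp$. With $s=-c\,h_k(q)$ and $c>0$ small we get
\[
\tfrac12c^k|h_k(q)|^{k+1}\leq\sum_{i<k}|h_i(q)|
\]
for all $q$ near $p$. This contradicts \eqref{points} and proves \eqref{odd}.

\subsection*{Step 4: The series $\tilde r$ vanishes}
Suppose that $\tilde r\neq0$. Let $k\geq1$ be maximal with $\tilde r\in(y)^k$, and let $Q(u,y)\neq0$ be the part of $\tilde r$ of degree $k$ in $y$.

First let $k\geq3$ be odd, and take $W=\sum c_j\,\partial/\partial t_j$ with $c\in\R^d$. By \eqref{HW},
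\[
H_W\equiv\tfrac14(c\cdot\partial_y)^2Q\quad\bmod (y)^{k-1}.
\]
By \eqref{odd} with $m=k-2$, we get $(c\cdot\partial_y)^2Q=0$ for all $c$. This is impossible. So $k=1$ or $k$ is even.

Let $\mathcal E$ be the set of holomorphic fields $W=\sum a_j(t)\,\partial/\partial t_j$ with $W\tilde r\in(y)^k$. Equivalently,
\[
\sum a_j(u)\,\partial Q/\partial y_j=0 .
\]
This is an $\F[[t]]$-module, and it is invariant under $W\mapsto W^*$ because $Q$ is real. It contains $Y^\sharp$, and therefore also $\Lambda=(Y^\sharp)^*=(\bar Y)^\sharp$. We claim that
\begin{equation}\label{mixed}
\bar\Lambda W\tilde r\in(y)^k,\qquad W\in\mathcal E.
\end{equation}

Let $k$ be even and $W\in\mathcal E$. Then $\bar WW\tilde r\in(y)^{k-1}$, and it agrees with $H_W$ modulo $(y)^k$ by \eqref{HW}. By \eqref{odd}, $\bar WW\tilde r\in(y)^k$. The expression $\bar W'W\tilde r$ is sesquilinear in $(W,W')$, so \eqref{mixed} follows by polarization. If $k=1$, then at $y=0$ we have, by \eqref{null},
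\[
\bar\Lambda W\tilde r=\sum_{j,l}[r_{j\bar l}]^\sharp\,b_l^\sharp\,W\Gamma_j=\sum_j(Yr_j)^\sharp\,W\Gamma_j=\lambda^\sharp\,W\tilde r=0 .
\]
So \eqref{mixed} holds in both cases.

The field $Y^\sharp+\bar\Lambda$ has the form $\sum a_j(t)\,\partial/\partial t_j+a_j(\bar t)\,\partial/\partial\bar t_j$. It maps each $y_j$ into $(y)$, and so it preserves $(y)^k$. For $W\in\mathcal E$ we thus get
\[
[Y^\sharp,W]\tilde r=Y^\sharp W\tilde r\equiv-\bar\Lambda W\tilde r\equiv0\quad\bmod(y)^k .
\]
Hence $\mathcal E$ is stable under bracketing with $Y^\sharp$. Applying the star, we see that it is also stable under bracketing with $\Lambda$. It follows that $X^\sharp\in\mathcal E$ for all $X\in\mathfrak g$. In particular $\partial/\partial t_j=D_j^\sharp\in\mathcal E$, so $\partial Q/\partial y_j=0$ for all $j$. This is a contradiction, and we conclude that $\tilde r=0$.

\subsection*{Step 5: Disks}
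Let $\phi$ be a holomorphic map from a neighborhood of the closed unit disk into a small neighborhood of $p$, with $|r\circ\phi|\leq\delta$ and $\delta$ small. Then
\begin{equation}\label{disk}
|\phi'(0)|\leq C\delta^\eta .
\end{equation}
To see this, note that $\phi-2\delta e_n$ takes its values in $\{-3\delta\leq r\leq-\delta\}$. Composing it with a function from (C) gives a function bounded by $1$ whose Laplacian is at least $c'\delta^{-2\eta}|\phi'|^2$. Green's formula and the subharmonicity of $|\phi'|^2$ then give \eqref{disk}.

Since $\bar Yz\neq0$, we have $D_iz\neq0$ for some $i$. Let $\zeta(s)$ be the restriction of $\Gamma$ to the $t_i$-axis, with $s$ now complex. Then $\zeta'(0)\neq0$, and $\hat r(\zeta(s),\zeta^*(\bar s))=0$ by Step 4. Fix $m$ with $(m+1)\eta>2$. Truncate $\zeta$ after degree $m$ and clear denominators as in Step 3. We get holomorphic polynomials $\zeta_q(s)$ with
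\[
r(q+\zeta_q(s))=\sum_{j+l\leq m}h_{jl}(q)s^j\bar s^l+O(|s|^{m+1}),\qquad h_{jl}\in\pp,
\]
such that some component $a(q)$ of $\zeta_q'(0)$ is not in $\pp$.

For small $c>0$, use \eqref{points} to find $q$ close to $p$ with $\sum|h_{jl}(q)|<\varrho^{m+1}$, where $\varrho=c|a(q)|>0$. The disk $\phi(s)=q+\zeta_q(\varrho s)$ satisfies
\[
|r\circ\phi|\leq C\varrho^{m+1},\qquad |\phi'(0)|\geq\varrho|a(q)|\geq\varrho^2,
\]
with $C$ independent of $c$. By \eqref{disk}, $\varrho^2\leq C'\varrho^{(m+1)\eta}$. As $c\to0$ we have $\varrho\to0$, and this is a contradiction. \qed

\end{document}
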